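\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\title[Optimal exponents in the fractal uncertainty principle]{The optimal improvement over the volume bound in the fractal uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\II}{\mathbf I}
\newcommand{\HH}{\mathbf H}
\newcommand{\DD}{\mathbf D}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand*\dif{\mathop{}\!\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
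\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
For Ahlfors--David regular subsets of $\RR^d$ whose dimensions sum to at most $d$, we determine up to a constant factor the best improvement over the volume bound in the fractal uncertainty principle, as a function of the regularity constant $C_R$. For two sets of dimension $\delta\le\frac12$ in $\RR$ it is $C_R^{-4(1-2\delta)/(\delta(1-\delta))}/\log C_R$. We also extend the theorem of Backus--Leng--Tao to non-doubling measures which are nonorthogonal in mean square, with an exponent of optimal order when $d\ge2$. As corollaries we obtain the optimal additive energy exponent for regular measures, and explicit essential spectral gaps.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{fractal uncertainty principle} limits the extent to which a function and its Fourier transform can both live near fractal sets. Dyatlov and Zahl \cite{DZ} introduced such bounds in order to produce essential spectral gaps on hyperbolic manifolds, and the exponent in the bound is the size of the gap. This paper is about how large that exponent is.

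For $0<h<1$ let $\mathscr F_hf(x):=(2\pi h)^{-d/2}\int_{\RR^d}e^{-ix\cdot y/h}f(y)\dif y$, and let $X_h$ be the $h$-neighborhood of a set $X$. The bounds in question are
\begin{equation}\label{e:fup}
\|1_{X_h}\mathscr F_h1_{Y_h}\|_{L^2\to L^2}\lesssim h^\beta ,
\end{equation}
where $X$ and $Y$ are regular in the following sense.

\begin{definition}
A Borel measure $\mu$ on $\RR^d$ with compact support $X$ is \emph{$\delta$-regular} on scales $[\rho,1]$ with constant $C_R\ge1$ if, for all $r\in[\rho,1]$, we have $\mu(B(x,r))\le C_Rr^\delta$ for $x\in\RR^d$ and $\mu(B(x,r))\ge C_R^{-1}r^\delta$ for $x\in X$. We then also call $X$ $\delta$-regular.
\end{definition}

Let $X$ be $\delta$-regular, let $Y$ be $\delta'$-regular, and put $\kappa:=d-\delta-\delta'$. Estimating the Hilbert--Schmidt norm gives the \emph{volume bound} $\beta=\kappa/2$, and unitarity gives $\beta=0$. The following improvements are the closest to our work.
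\begin{enumerate}
\item For $d=1$ and $\delta=\delta'$, Dyatlov--Jin \cite{DJ18} used Dolgopyat's method \cite{Dol} to improve the volume bound by $(5C_R)^{-160/(\delta(1-\delta))}$.
\item For $\delta\notin\ZZ$ and $\kappa$ very close to $0$, additive energy estimates \cite{DZ,CT} give an improvement which is polynomial in $C_R$ if $d=1$ and quasipolynomial if $d\ge2$.
\item Backus--Leng--Tao \cite{BLT} improved the volume bound in every dimension under a nonorthogonality condition. For limit sets of Zariski dense convex cocompact groups, Baker--Khalil--Sahlsten \cite{BKS} used the flattening theorem of \cite{Kh} to make the improvement independent of the doubling constant.
\item Improvements over $\beta=0$, which are the relevant ones when $\kappa<0$, were proved in \cite{BD18,HS,Co}.
\end{enumerate}

\subsection{The main theorems}
Fix closed boxes $I_0,J_0\subset\RR^d$, a real phase $\Phi\in C^2(I_0\times J_0)$ and a symbol $p\in C^1(I_0\times J_0)$. Given measures $\mu,\nu$ with supports $X,Y$, define $\B_h:L^2(\nu)\to L^2(\mu)$ by
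$$\B_hf(x):=1_{I_0}(x)\int_{J_0}e^{i\Phi(x,y)/h}p(x,y)f(y)\dif\nu(y).$$
For points $x,x'\in I_0$ and $y,y'\in J_0$ write
$$\Delta\Phi:=\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y').$$
In \cite{BLT}, $(X,Y)$ is called \emph{nonorthogonal} with constant $c_N\in(0,1]$ if any two balls of radii $r,s\in(h,1)$, centered on $X$ and $Y$ respectively, contain points $x,x'\in X$ and $y,y'\in Y$ with $|\Delta\Phi|\ge c_Nrs$. The main theorem there, \cite[Theorem 1.4]{BLT}, gives $\|\B_h\|\lesssim h^{\varepsilon_0}$ for doubling measures with nonorthogonal supports. Finding sharp exponents is left open in \cite[\S1.1.1]{BLT}.

Our first theorem finds the sharp order of $\varepsilon_0$ for regular measures. If $\lceil\delta\rceil+\lceil\delta'\rceil\le d$, then $X$ and $Y$ can lie in orthogonal subspaces, and regularity alone gives no decay. The theorem covers all other pairs of dimensions with $\kappa\ge0$. For these pairs the fractional parts $\alpha,\alpha'$ of $\delta,\delta'$ are nonzero, and $\kappa=1-\alpha-\alpha'$.

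\begin{theorem}\label{t:main}
Let $0<\delta,\delta'<d$ satisfy $\delta+\delta'\le d<\lceil\delta\rceil+\lceil\delta'\rceil$. For $C_X,C_Y\ge1$ set
\begin{equation}\label{e:eps}
\varepsilon_*:=\frac{L^{-2(d-\delta-\delta')}}{\log L},\qquad
L:=\min\Big\{(2C_X)^{\frac2{\alpha(1-\alpha)}},\ (2C_Y)^{\frac2{\alpha'(1-\alpha')}}\Big\}.
\end{equation}
There are $c,C>0$, depending only on $d,\delta,\delta'$, with the following properties.
\begin{enumerate}
\item[(a)] Let $\mu$ be $\delta$-regular with constant $C_X$ and $\nu$ be $\delta'$-regular with constant $C_Y$, on scales $[h^{2/3},1]$. If $\Phi\in C^3$ and $\partial^2_{xy}\Phi$ is everywhere invertible, then
$$\|\B_h\|_{L^2(\nu)\to L^2(\mu)}\lesssim h^{c\varepsilon_*}.$$
\item[(b)] If $C_X,C_Y\ge C$, there are such measures on $I_0=J_0=[0,1]^d$, regular on all scales in $(0,1]$, for which $\|\B_h\|\gtrsim h^{C\varepsilon_*}$ along a sequence $h\to0$ when $\Phi=-x\cdot y$ and $p=1$.
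\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:fup}
Let $\delta,\delta'$ be as above, and let $X,Y\subset[0,1]^d$ be regular of these dimensions on scales $[h,1]$ with constants $C_X,C_Y$. Then \eqref{e:fup} holds with $\beta=\kappa/2+c\varepsilon_*$. If $C_X,C_Y\ge C$, it can fail with $\beta=\kappa/2+C\varepsilon_*$.
\end{corollary}

Our second theorem applies to arbitrary measures and contains \cite[Theorem 1.4]{BLT}. Without doubling, no condition on the supports can suffice, since the measures might have atoms. We therefore average the nonorthogonality condition. Write $\mu_E$ for the restriction of $\mu$ to $E$, normalized to have mass one.

\begin{definition}\label{d:ms}
Probability measures $\mu$ on $I_0$ and $\nu$ on $J_0$ are \emph{nonorthogonal in mean square} at scale $h$, with constant $\gamma\in(0,1]$, if
$$\E|\Delta\Phi|^2\ge\gamma h^2$$
for all $x_0\in X$, $y_0\in Y$ and $r\in[h^{2/3},h^{1/3}]$, where $x,x'\sim\mu_{B(x_0,r)}$ and $y,y'\sim\nu_{B(y_0,h/r)}$ are independent.
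\end{definition}

Dividing $\Phi$ and $h$ by the same constant, we can arrange that $\|\partial^2_{xy}\Phi\|\le1$ in operator norm.

\begin{theorem}\label{t:ms}
Let $\|\partial^2_{xy}\Phi\|\le1$, and let $\mu,\nu$ be nonorthogonal in mean square at scale $h$ with constant $\gamma$. Then
$$\|\B_h\|_{L^2(\nu)\to L^2(\mu)}\lesssim h^{c_d\gamma/\log(2/\gamma)},$$
where $c_d>0$ depends only on $d$. For $d\ge2$, the order $\gamma/\log(2/\gamma)$ is optimal as $\gamma\to0$.
\end{theorem}

\begin{corollary}\label{c:doubling}
Let $\|\partial^2_{xy}\Phi\|\le1$, and let $\mu,\nu$ be probability measures on $I_0,J_0$ whose supports are nonorthogonal with constant $c_N$. Suppose that
\begin{equation}\label{e:growth}
\mu(B(x,R))\le A(R/r)^D\mu(B(x,r))\qquad(x\in X,\ h^{3/4}\le r\le R\le h^{1/4}),
\end{equation}
and likewise for $\nu$. Then the bound of Theorem \ref{t:ms} holds with $\gamma=A^{-2}(c_N/C_d)^{D+2}$.
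\end{corollary}

\subsubsection{Comparison of uncertainty exponents}
For $d=1$, $\delta=\delta'\le\frac12$ and $C_X=C_Y=C_R\ge2$, the quantity $\varepsilon_*$ is comparable to
$$C_R^{-\frac{4(1-2\delta)}{\delta(1-\delta)}}\big/\log C_R.$$
Thus the number $160$ in \cite{DJ18} becomes $4(1-2\delta)$, and at $\delta=\frac12$ the dependence on $C_R$ is logarithmic. In the range of Theorem \ref{t:main} a dimension count makes nonorthogonality automatic at small scales, so what is new there is the size of the exponent.

For small $h$, measures with doubling constants $C_D(X),C_D(Y)$ satisfy \eqref{e:growth} with $D=\log_2\max(C_D(X),C_D(Y))$ and $A=C_d^D$. Up to logarithms, Corollary \ref{c:doubling} lowers the power of $c_N$ in the exponent of \cite{BLT} from $4+20\log_2(C_D(X)C_D(Y))$ to $D+2$. We show in \S\ref{s:exD} that, for $d\ge2$ and $D\ge1$, no power below $D$ is possible under \eqref{e:growth}. We do not find the exact power between $D$ and $D+2$, and we do not treat the improvement over $\beta=0$ when $\kappa<0$.

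\subsubsection{Applications to additive energy and spectral gaps}

\begin{corollary}\label{c:energy}
Let $\delta\in(0,d)\setminus\ZZ$, and let $\mu$ be $\delta$-regular on scales $[h,1]$ with constant $C_R$ and $\diam X\le1$. Then, with $c=c(d,\delta)>0$,
$$\mu^{\otimes4}\{|x_1+x_2-x_3-x_4|\le h\}\lesssim h^{\delta+c/\log(2C_R)}.$$
\end{corollary}

The order $1/\log C_R$ matches the example in \cite[\S6.8.3]{DZ}. Cladek--Tao \cite{CT} obtained a gain of order $C_R^{-25}$ for $d=1$, and a quasipolynomial gain for $d\ge2$. Tyrrell \cite{Ty} recently obtained the order $1/\log C_R$ in the weaker sumset estimate, for $\delta<1$. He also reports forthcoming work of Murphy on the energy, with gain $1/(\log C_R\log\log\log C_R)$.

\begin{corollary}\label{c:gap}
Let $d$ be odd, and let $M=\Gamma\backslash\mathbb H^{d+1}$ be convex cocompact with limit set $\Lambda\subset\RR^d$ of dimension $\delta\in(\frac{d-1}2,\frac d2]$. Let $C_R$ be a regularity constant for $\Lambda$ on scales $(0,1]$, and take $\delta'=\delta$ and $C_X=C_Y=C_R$ in \eqref{e:eps}. Then the continuation of $(-\Delta_M-d^2/4-\lambda^2)^{-1}$ has only finitely many poles with $\operatorname{Im}\lambda>\delta-\frac d2-c\varepsilon_*$.
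\end{corollary}

The limit set is regular by \cite{Su}. For surfaces, gaps independent of $C_R$ are known \cite{BD17,CD}. They use the nonlinearity of the hyperbolic problem, and by Theorem \ref{t:main}(b) they have no analogue for general phases.

\subsection{Idea of the proof}
\subsubsection{Model problem: Cantor sets with interval alphabets}
Consider the numbers whose base $N$ digits are less than $N^\alpha$, and those whose digits are less than $N^{\alpha'}$. Discrete versions of these sets appear in \cite{DJ17}. If $2\pi h=N^{-K}$, a pair of digits contributes to $xy/h$ either a multiple of $2\pi$ or a term $O(N^{-\kappa})$. Each of the $K$ scales therefore reduces the norm only by a factor $1-O(N^{-2\kappa})$. The first set has regularity constant about $N^{\alpha(1-\alpha)/2}$, and this explains \eqref{e:eps}.

At scale $e^{-t}$ the first set looks alternately like an interval and like a point, with period $P=\log N$ in $t$. Adding $q$ independent random points of the set stretches each interval by $\sqrt q$, which raises the dimension by $(\log q)/2P$. We prove that every regular measure gains this much, up to $O(1/P)$ (Theorem \ref{t:flat}). Jensen's inequality with $q\approx e^{2\kappa P}$ then gives Theorem \ref{t:main}(a).

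\subsubsection{Gaussian observations}
We can afford to lose only a bounded amount of entropy per period. This rules out pigeonholing the measure into uniform pieces. Instead, we observe a random point through Gaussian noise of size $e^{-t}$ and record the normalized posterior covariance. Its trace is exactly the rate of growth of information, and its large eigenvalues mark the directions in which the measure branches. Regularity forces the number of such directions to change in every period. An integration by parts shows that a distribution which is nearly invariant under convolution must start branching in the extra direction about $\frac12\log q$ units of time earlier.

\subsubsection{Relation to earlier methods}
The passage from flattening to uncertainty follows \cite{DZ,CT,BKS}. Multiscale entropy growth under convolution goes back to Hochman \cite{Ho}, and the chain rule replaces pigeonholing in \cite{Ty}. Gaussian smoothing and Fisher information were applied to fractal measures by Kittle \cite{Ki}. The coupling in \S\ref{s:powers} is in the spirit of the entropic Balog--Szemer\'edi--Gowers lemma \cite{Ta}. The main new steps are Lemmas \ref{l:key} and \ref{l:count}.

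Theorem \ref{t:ms} uses the induction on scales of \cite{DJ18,BLT}. We replace their adapted trees by random grids, as in nonhomogeneous harmonic analysis \cite{NTV}, and we use weights to absorb the bad cubes.

\subsection{Outline of the paper}
After the preliminaries of \S\ref{s:prelim}, we prove three lemmas on branching in \S\ref{s:branch}. We combine them in \S\ref{s:flat} to prove Theorem \ref{t:main}(a). The upper bounds in Theorem \ref{t:ms} and Corollary \ref{c:doubling} are proved in \S\ref{s:induction}. All optimality claims are proved in \S\ref{s:examples}, and the remaining corollaries in \S\ref{s:app}.

\section{Preliminaries}\label{s:prelim}

Constants $c,C,C_1,\dots$ depend only on $d,\delta,\delta'$ and the parameter $\sigma$ introduced below, and $C_d$ depends only on $d$. They never depend on regularity constants or on $\gamma$. We write $a\asymp b$ for $cb\le a\le Cb$. The constants in $\lesssim$ and $O(\cdot)$ may depend on all fixed parameters, but not on $h$. Balls are closed, and $g_r$ is the centered Gaussian density on $\RR^d$ with covariance $r^2\mathrm{Id}$.

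\subsection{Information theory}
We write $\HH$, $\II$ and $\DD$ for differential entropy, mutual information and relative entropy. We use the chain rule and the data processing inequality freely. For probability measures with densities $\pi,\pi'$ one has $\int(\sqrt\pi-\sqrt{\pi'})^2\le\DD(\pi\|\pi')$, so by Cauchy--Schwarz
\begin{equation}\label{e:hell}
|\E_\pi f-\E_{\pi'}f|\le\DD(\pi\|\pi')^{1/2}\big(\|f\|_{L^2(\pi)}+\|f\|_{L^2(\pi')}\big).
\end{equation}

Let $\xi$ be a square integrable random vector in $\RR^d$, and let $U$ be another random variable. Put $\xi^t:=\xi+e^{-t}Z$, where $Z$ is a standard Gaussian vector independent of everything else, and define
$$M_\xi(t):=e^{2t}\,\E\Cov(\xi\mid\xi^t),\qquad M_{\xi|U}(t):=e^{2t}\,\E\Cov(\xi\mid\xi^t,U).$$
The identity of Guo--Shamai--Verd\'u \cite[Theorem 2]{GSV}, with signal-to-noise ratio $e^{2t}$, reads
\begin{equation}\label{e:immse}
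\II(\xi;\xi^t)=\int_{-\infty}^t\tr M_\xi,\qquad\II(\xi;\xi^t\mid U)=\int_{-\infty}^t\tr M_{\xi|U}.
\end{equation}
The second formula is the first one applied to the conditional laws.

Let $v:=e^t(\xi-\E[\xi\mid\xi^t])$ and $\zeta:=\E[Z\mid\xi^t]$. Then $v=\zeta-Z$, so $\E|v|^4$ and $\E|\zeta|^4$ are at most $C_d$. Since conditional expectations are orthogonal projections,
\begin{equation}\label{e:order}
0\le M_{\xi|U}(t)\le M_\xi(t)=\E\,vv^{\mathsf T}=\mathrm{Id}-\E\,\zeta\zeta^{\mathsf T}
\end{equation}
as quadratic forms, and
\begin{equation}\label{e:iota}
\iota_U(t):=\tr\big(M_\xi(t)-M_{\xi|U}(t)\big)=\E\big|\E[v\mid\xi^t,U]\big|^2.
\end{equation}
As $U$ and $\xi^t$ are independent given $\xi$, the chain rule and \eqref{e:immse} give
\begin{equation}\label{e:side}
\II(\xi^t;U)=\II(\xi;\xi^t)-\II(\xi;\xi^t\mid U)=\int_{-\infty}^t\iota_U.
\end{equation}

\subsection{Two operator bounds}
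For probability measures $\mu,\nu$, let $\K_{\mu,\nu}:L^2(\nu)\to L^2(\mu)$ be the operator with kernel $e^{i\Phi/h}$. Its norm is at most $1$. With $x,x'\sim\mu$ and $y,y'\sim\nu$ independent,
\begin{equation}\label{e:box}
\|\K_{\mu,\nu}\|^4\le\|\K_{\mu,\nu}^*\K_{\mu,\nu}\|_{\mathrm{HS}}^2=\E\cos(\Delta\Phi/h).
\end{equation}
For any operator $\B:L^2(\nu)\to L^2(\mu)$ and any finite partitions $\{E\}$, $\{F\}$ of the two spaces, Cauchy--Schwarz gives
\begin{equation}\label{e:block}
\|\B\|^2\le\sum_{E,F}\|1_E\B1_F\|^2.
\end{equation}

\section{Branching of regular measures}\label{s:branch}

In \S\S\ref{s:branch}--\ref{s:powers}, let $\delta=k+\alpha$ with $k\in\{0,\dots,d-1\}$ and $0<\alpha<1$. Let $\mu$ be $\delta$-regular on scales $[h,1]$ with constant $C_R$, and assume $0\in X$. Put $\mu_0:=\mu_{B(0,1)}$ and $T:=\log(1/h)$. We fix any $\ell\ge\log C_R+C_d$, where $C_d\ge1$ is large enough for the next lemma, and set
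$$P:=\frac{2\ell}{\alpha(1-\alpha)}.$$

\subsection{Growth of information}

\begin{lemma}\label{l:reg}
For every random vector $\xi$ in $X\cap B(0,1)$ there is a nondecreasing function $\theta:[0,T]\to[0,\infty)$ such that $\theta\le\DD(\Law\xi\|\mu_0)+O(1)$ and
$$\big|\II(\xi;\xi^t)+\theta(t)-\delta t-\log\mu(B(0,2))\big|\le\ell\qquad(0\le t\le T).$$
\end{lemma}

\begin{proof}
Let $\mu_1:=\mu_{B(0,2)}$, $r:=e^{-t}$ and $\theta(t):=\DD(\Law\xi^t\|\mu_1*g_r)$. By data processing, $\theta$ is nondecreasing and at most $\DD(\Law\xi\|\mu_1)=\DD(\Law\xi\|\mu_0)+O(1)$. Put $S(y):=\int_{B(0,2)}e^{-|y-x|^2/2r^2}\dif\mu(x)$. Since $\II(\xi;\xi^t)=\HH(\xi^t)-\frac d2\log(2\pi er^2)$, we have
$$\II(\xi;\xi^t)+\theta(t)=\log\mu(B(0,2))-\E\log S(\xi^t)-d/2.$$
Summing over a grid of cubes of diameter $r$ gives $S\le C_dC_Rr^\delta$. Keeping only the ball $B(\xi,r)$ gives $S(\xi+rZ)\ge e^{-(|Z|+1)^2/2}C_R^{-1}r^\delta$. Taking logarithms and expectations proves the lemma.
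\end{proof}

\subsection{Integration by parts}
Let $\lambda_1\ge\dots\ge\lambda_d$ denote the eigenvalues of a symmetric matrix. Suppose that $\xi$ branches in $k+1$ directions at time $t$, while $V=U+\xi$ fails to do so at an earlier time $s$. The next lemma says that $U$ or $V$ then reveals information about $\xi$ at a rate of order at least $e^{-2(t-s)}$.

\begin{lemma}\label{l:key}
Let $\xi,U,V$ be square integrable random vectors with $V=U+\xi$, and let $t_*\in\RR$. Put
$$m:=\lambda_{k+1}(M_{\xi|U}),\quad n:=1-\lambda_{k+1}(M_V),\quad\iota:=\iota_U+\iota_V,\quad\epsilon:=\int_{-\infty}^{t_*}\iota.$$
Then for $s\le t\le t_*$,
$$m(t)\,n(s)^2\le C_d\big(e^{t-s}\sqrt{\iota(t)}+e^{s-t}+\sqrt\epsilon+e^{t-t_*}\big).$$
\end{lemma}

\begin{proof}
Write $V^s=V+e^{-s}Z'$ and $\E[Z'\mid V^s]=\zeta(V^s)$. Define vector fields
$$\phi:=\zeta/\max(1,|\zeta|),\qquad\psi:=\phi*g_{e^{-s}},$$
and let $\Psi:=e^{-s}\nabla\psi$ be the rescaled Jacobian matrix. Then $|\psi|\le1$, $|\Psi|\le C_d$ and $|\nabla^2\psi|\le C_de^{2s}$. Differentiating the Gaussian gives $\Psi(w)=\E[\phi(w+e^{-s}Z')Z'^{\mathsf T}]$. Hence, abbreviating $\zeta=\zeta(V^s)$,
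$$\overline\Psi:=\E\,\Psi(V)=\E\frac{\zeta\zeta^{\mathsf T}}{\max(1,|\zeta|)}\ge0.$$
We bound $\tr(M_\xi(t)\overline\Psi)$ from both sides.

By \eqref{e:order}, $M_\xi(t)\ge m(t)\Pi$ for an orthogonal projection $\Pi$ of rank $k+1$. Also, the form $\E\zeta\zeta^{\mathsf T}=\mathrm{Id}-M_V(s)$ is at least $n(s)$ on the unit vectors of a subspace of dimension $d-k$. This subspace meets the range of $\Pi$ in a unit vector $e$. By Cauchy--Schwarz,
$$n(s)^2\le\big(\E\langle\zeta,e\rangle^2\big)^2\le\langle e,\overline\Psi e\rangle\,\E\big[|\zeta|^2\max(1,|\zeta|)\big]\le C_d\langle e,\overline\Psi e\rangle.$$
Therefore
\begin{equation}\label{e:k1}
m(t)n(s)^2\le C_d\tr(M_\xi(t)\overline\Psi).
\end{equation}

Let $v=e^t(\xi-\E[\xi\mid\xi^t])$. The vector $V-e^{-t}v=U+\E[\xi\mid\xi^t]$ is a function of $(\xi^t,U)$. So \eqref{e:iota} gives
$$|\E\langle v,\psi(V-e^{-t}v)\rangle|\le\sqrt{\iota_U(t)},\qquad|\E\langle v,\psi(V)\rangle|\le\sqrt{\iota_V(t)}.$$
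By Taylor's theorem, $\psi(V)-\psi(V-e^{-t}v)$ differs from $e^{s-t}\Psi(V)v$ by at most $C_de^{2(s-t)}|v|^2$. Subtracting the two expectations, we get
\begin{equation}\label{e:k2}
\E\langle v,\Psi(V)v\rangle\le2e^{t-s}\sqrt{\iota(t)}+C_de^{s-t}.
\end{equation}

It remains to decouple $v$ from $V$. Realize $\xi^t$ as $\xi^{t_*}$ plus an independent Gaussian vector, and put $v':=e^t(\xi^{t_*}-\E[\xi\mid\xi^t])$. Then $\|v-v'\|_{L^4}\le C_de^{t-t_*}$. By data processing and \eqref{e:side}, $\II(v';V)\le\II(\xi^{t_*};V)\le\epsilon$. Apply \eqref{e:hell} to the function $\langle v',\Psi(V)v'\rangle$, comparing the law of $(v',V)$ with the product of its marginals, and then replace $v'$ by $v$. This gives
$$\big|\E\langle v,\Psi(V)v\rangle-\tr(M_\xi(t)\overline\Psi)\big|\le C_d(\sqrt\epsilon+e^{t-t_*}).$$
Together with \eqref{e:k1} and \eqref{e:k2}, this proves the lemma.
\end{proof}

\subsection{Counting gaps}
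The third lemma concerns functions of one real variable. In the application, $u$ and $u+z$ will be the rates of growth of information for $\xi$ and $V$, and $b$ will be the indicator of a small exceptional set.

\begin{lemma}\label{l:count}
Given $\sigma\in(0,1)$ and $C_1\ge1$, there is $C_2=C_2(d,\alpha,\sigma,C_1)\ge1$ with the following property. Suppose that
\begin{equation}\label{e:G}
C_2\le G\le(1-\sigma)(1-\alpha)P.
\end{equation}
Let $u,z,b,m,n$ be bounded nonnegative measurable functions on a compact interval $Q$, with $m,n\le1$. Let $\theta$ be nondecreasing on $Q$, with total increment $\Theta$. Assume that
\begin{equation}\label{e:h1}
u\le k+d(m+b),\qquad u+z\ge k+1-dn,\qquad z+b\ge1-m-n,
\end{equation}
and that for all $s\le t$ in $Q$,
\begin{gather}
-2\ell-(\theta(t)-\theta(s))\le\int_s^t(u-\delta)\le2\ell,\label{e:h2}\\
m(t)n(s)^2\le C_1(e^{t-s-G}+e^{s-t}).\label{e:h3}
\end{gather}
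Then
$$\int_Qz\ge\frac{G-C_2}P|Q|-C_2\Big(G+\frac GP\Theta+\int_Qb\Big).$$
\end{lemma}

\begin{proof}
Constants in this proof may depend on $C_1$. Replacing $m,n$ by their upper semicontinuous envelopes preserves the hypotheses, since \eqref{e:h3} is trivial for $s=t$. So we may assume that their superlevel sets are closed.

Put $w:=\min(m,n)$. By \eqref{e:h3}, within any interval of length $G/2$ the set $\{w\ge\lambda\}$ has diameter at most $\log(2C_1/\lambda^3)$. Integrating over $\lambda\in(0,1)$ and covering $Q$ by such intervals gives
\begin{equation}\label{e:w}
\int_Qw\le C(1+|Q|/G).
\end{equation}

\emph{Cycles.} Let $A:=d/(\alpha(1-\alpha))$ and $\tau:=\sigma/(4+4A)$. Fix $C_3$ with $2C_1e^{-C_3}<\tau^3$; we will take $C_2\ge C_3$. Starting from $t_0:=\min Q$, define
$$s_i:=\min\{s\ge t_{i-1}:n(s)\ge\tau\},\qquad t_i:=\min\{t\ge s_i+C_3:m(t)\ge\tau\}.$$
Here the minimum of the empty set is $\max Q$, and we stop when $t_i=\max Q$. The $i$th \emph{cycle} consists of $Q':=[t_{i-1},s_i]$ and $Q'':=[s_i,t_i]$. We have $n<\tau$ in the interior of $Q'$, and $m<\tau$ on $(s_i+C_3,t_i)$.

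\emph{Every cycle except the last contains a long gap.} In such a cycle, let $s'$ be the last point of $[s_i,t_i-C_3]$ with $n(s')\ge\tau$, and put $\Gamma:=[s',t_i]$. Since $m(t_i)n(s')^2\ge\tau^3$ and $|\Gamma|\ge C_3$, \eqref{e:h3} forces $|\Gamma|\ge G-C_3$.

By \eqref{e:h3} with $s=s'$, the integral of $m$ over $\Gamma\cap[s',s'+G]$ is at most $C$. On the rest of $\Gamma$ we have $m<\tau$ almost everywhere. By \eqref{e:h3} with $t=t_i$, the integral of $n$ over $\Gamma\cap[t_i-G,t_i]$ is at most $C$, and $n<\tau$ almost everywhere on the rest. Thus $\int_\Gamma(m+n)\le C+2\tau(|\Gamma|-G)_+$. As $2\tau(1+A)\le1$, the last inequality of \eqref{e:h1} yields
\begin{equation}\label{e:gap}
\int_\Gamma(z+b-Am)\ge|\Gamma|-(1+A)\int_\Gamma(m+n)\ge G-C_4.
\end{equation}

\emph{The length of a cycle.} Put $\rho:=(G-C_4-AC_3)/P$. If $C_2$ is large, then $0\le\rho\le(1-\sigma)(1-\alpha)$. By \eqref{e:h1} and \eqref{e:h2},
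$$(1-\alpha)|Q'|\le2\ell+\int_{Q'}(z+dn),\qquad\alpha|Q''|\le2\ell+\theta(t_i)-\theta(s_i)+d\int_{Q''}(m+b).$$
Multiply these by $\rho/(1-\alpha)$ and $\rho/\alpha$ and add them. The result is
\begin{equation}\label{e:cycle}
\rho(t_i-t_{i-1})\le\rho P+\int_{Q'}\big((1-\sigma)z+\rho An\big)+\int_{Q''}\rho A(m+b)+\rho A\big(\theta(t_i)-\theta(s_i)\big).
\end{equation}

Let $\tilde z:=z+b+\rho Aw$. At a point where $n<\tau$, either $m\ge\tau$ and $n=w$, or $m<\tau$ and $z+b\ge\frac12$. In the second case $\rho An\le\sigma(z+b)$. Hence the first integrand in \eqref{e:cycle} is at most $\tilde z$. In the same way, $\rho Am\le\tilde z$ on $(s_i+C_3,t_i)$. On the rest of $Q''$ we have $\tilde z-\rho Am\ge-A$. By \eqref{e:gap}, it follows that
$$\int_{Q''}(\tilde z-\rho Am)\ge G-C_4-AC_3=\rho P$$
in every cycle except the last. In the last cycle this integral is at least $-AC_3\ge\rho P-G$. Summing \eqref{e:cycle} over all cycles, we obtain
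$$\rho|Q|\le\int_Q\tilde z+A\int_Qb+\rho A\Theta+G.$$
Finally, $\rho\int_Qw\le C(1+|Q|/P)$ by \eqref{e:w}, and the lemma follows.
\end{proof}

\section{Flattening}\label{s:flat}

\subsection{Summing over scales}
Fix $\sigma\in(0,1)$. Let $C_2$ be given by Lemma \ref{l:count} for a sufficiently large dimensional constant $C_1$.

\begin{proposition}\label{p:entropy}
Let $G$ satisfy \eqref{e:G}. Let $\xi$ take values in $X\cap B(0,1)$, let $V=U+\xi$ be square integrable, and suppose that
\begin{equation}\label{e:D}
D:=\E\,\DD\big(\Law(\xi\mid U)\,\|\,\mu_0\big)+\E\,\DD\big(\Law(\xi\mid V)\,\|\,\mu_0\big)\le e^{-2G}\,\frac TP.
\end{equation}
Then $\II(V;V^T)\ge\big(\delta+\frac{G-C}P\big)T-O(1)$.
\end{proposition}

\begin{proof}
Put $W:=GP$, $K:=\lfloor T/W\rfloor$ and $Q_j:=[jW,(j+1)W]$. Then $KW=T-O(1)$ and $K\le KG\le T/P$. For $0\le j\le K$ let $O_j:=\xi+e^{-jW}Z_j$, with independent standard Gaussian vectors $Z_j$, and let $\mathcal F_j:=(O_0,\dots,O_j)$.

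For $j<K$, condition on a value of $\mathcal F_j$. With respect to the conditional law of $(\xi,U,V)$, define
$$u_j:=\tr M_{\xi|U},\qquad z_j:=\tr M_V-u_j,$$
and define $m,n,\iota$ and $\epsilon=\epsilon_j$ as in Lemma \ref{l:key}, with $t_*=(j+1)W$. By \eqref{e:order}, $\E(u_j+z_j)$ is at most the unconditional $\tr M_V$. So \eqref{e:immse} gives
\begin{equation}\label{e:total}
\II(V;V^T)\ge\sum_{j<K}\E\int_{Q_j}(u_j+z_j).
\end{equation}

\emph{The sum of the $u_j$.} The vector $\xi^{jW}-O_j$ is Gaussian with covariance $2e^{-2jW}\mathrm{Id}$. Bounding $\HH(\xi^{jW}\mid U,\mathcal F_j)$ by its entropy gives $\II(\xi;\xi^{jW}\mid U,\mathcal F_j)\le\frac d2\log2$. Hence, by \eqref{e:immse},
$$\E\int_{Q_j}u_j\ge\II(\xi;O_{j+1}\mid U,\mathcal F_j)-C.$$
By the chain rule, these informations sum to at least $\II(\xi;O_K\mid U)-\II(\xi;O_0\mid U)$. The second term is bounded because $|\xi|\le1$. Applying Lemma \ref{l:reg} to the laws of $\xi$ given $U$, we find
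\begin{equation}\label{e:sumu}
\sum_{j<K}\E\int_{Q_j}u_j\ge\delta KW-D-CK-O(1).
\end{equation}

\emph{One interval.} Apply Lemma \ref{l:reg} to the laws of $\xi$ given $(\mathcal F_j,U)$, and average over $U$. This shows that $u_j$ satisfies \eqref{e:h2} on $Q_j$, with a function $\theta$ whose total increment obeys
\begin{equation}\label{e:Theta}
\Theta_j\le2\ell+\delta W-\int_{Q_j}u_j.
\end{equation}
We claim that
\begin{equation}\label{e:window}
\int_{Q_j}z_j\ge\frac{G-C_2}PW-C\Big(G+\frac GP\Theta_j+e^{2G}\epsilon_j\Big).
\end{equation}
Given $U$, the vector $V$ is a translate of $\xi$. Thus $M_V\ge M_{V|U}=M_{\xi|U}$, and each eigenvalue of $M_V$ is at least the corresponding eigenvalue of $M_{\xi|U}$. All these eigenvalues lie in $[0,1]$, so
$$u_j\le k+dm,\qquad u_j+z_j\ge k+1-dn,\qquad z_j\ge1-m-n\ge0.$$
If $\epsilon_j>e^{-G}$, the right side of \eqref{e:window} is at most $G^2-e^G\le0$, and there is nothing to prove.

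Otherwise, let $b$ be the indicator of the set of $t\in Q_j$ for which $\iota(t)>e^{-2G}$ or $t>t_*-G$. Then $\int b\le e^{2G}\epsilon_j+G$. After $m$ is replaced by $(1-b)m$, condition \eqref{e:h1} holds. Condition \eqref{e:h3} follows from Lemma \ref{l:key}, because $e^{-G/2}\le e^{t-s-G}+e^{s-t}$. So Lemma \ref{l:count} gives \eqref{e:window}.

\emph{The sum of the $z_j$.} By \eqref{e:side},
$$\E\epsilon_j=\II(O_{j+1};U\mid\mathcal F_j)+\II(O_{j+1};V\mid\mathcal F_j).$$
The chain rule and data processing give $\sum_j\E\epsilon_j\le\II(\xi;U)+\II(\xi;V)\le D$. By \eqref{e:sumu} and \eqref{e:Theta}, $\sum_j\E\Theta_j\le(2\ell+C)K+D+O(1)$. Since $\ell,G\le P$ and $e^{2G}D\le T/P$, summing \eqref{e:window} yields
$$\sum_{j<K}\E\int_{Q_j}z_j\ge\frac{G-C}PT-O(1).$$
Insert this and \eqref{e:sumu} into \eqref{e:total}.
\end{proof}

\subsection{Convolution powers}\label{s:powers}
Put $\eta_q:=\mu_0^{*q}*g_h$.

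\begin{theorem}\label{t:flat}
There is $C_5=C_5(d,\delta,\sigma)$ such that, for every integer $q\ge1$ with $\frac12\log q\le(1-\sigma)(1-\alpha)P$,
$$h^d\|\eta_q\|_{L^2}^2\lesssim h^{\delta+(\frac12\log q-C_5)/P}.$$
\end{theorem}

\begin{proof}
Let $R_q:=-\log(h^d\|\eta_q\|_2^2)$. We prove by induction on $q$ that
\begin{equation}\label{e:R}
R_q\ge\Big(\delta+\frac{\frac12\log q-C_5}P\Big)T-O(1).
\end{equation}
By Young's inequality $R_q$ is nondecreasing, and $\|\eta_1\|_2^2\le\|\eta_1\|_\infty\lesssim h^{\delta-d}$. If $C_5\ge C_2$, this gives \eqref{e:R} whenever $\frac12\log q\le C_2$.

Now assume \eqref{e:R}, and suppose that $G:=\frac12\log(q+1)$ satisfies \eqref{e:G}. If $R_{q+1}-R_q\ge e^{-2G}T/P$, then \eqref{e:R} holds for $q+1$, since $\frac12\log(1+\frac1q)\le\frac1{q+1}$.

In the opposite case, let $(\xi,U)$ have the law
$$\|\eta_{q+1}\|_2^{-2}\,\eta_q(u)\,\eta_{q+1}(u+x)\dif\mu_0(x)\dif u,$$
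and put $V:=U+\xi$. Then $V$ has density $f_V=\eta_{q+1}^2/\|\eta_{q+1}\|_2^2$. Let $f_U$ be the density of $U$. By Jensen's inequality, the quantity $D$ in \eqref{e:D} satisfies
\begin{align*}
D&=\E\log\frac{\eta_q(U)^2\,\eta_{q+1}(V)^2}{\|\eta_{q+1}\|_2^4\,f_U(U)f_V(V)}
=\E\log\frac{\eta_q(U)^2}{\|\eta_{q+1}\|_2^2\,f_U(U)}\\
&\le\log\frac{\|\eta_q\|_2^2}{\|\eta_{q+1}\|_2^2}=R_{q+1}-R_q.
\end{align*}
So Proposition \ref{p:entropy} applies, and it suffices to show that $\II(V;V^T)\le R_{q+1}+C$.

The probability density $\tilde\eta:=\mu_0^{*(q+1)}*g_{\sqrt2h}$ satisfies $\tilde\eta(v+hz)\ge2^{-d/2}e^{-|z|^2/2}\eta_{q+1}(v)$. By positivity of relative entropy and Jensen's inequality,
$$\HH(V^T)\le-\E\log\tilde\eta(V^T)\le C+\E\log\frac1{\eta_{q+1}(V)}\le C-\log\|\eta_{q+1}\|_2^2.$$
Subtracting $\frac d2\log(2\pi eh^2)$ gives the required bound. This proves \eqref{e:R} for $q+1$ if $C_5$ is large enough.
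\end{proof}

\subsection{Proof of Theorem \ref{t:main}(a)}
\subsubsection{The linear phase}
Let $\Phi=x\cdot y$, and let $\mu_0$ be as above with $C_R=C_X$. Let $\nu_0$ be a probability measure on $B(0,1)$ with $\sup_y\nu_0(B(y,h))\lesssim h^{\delta'}$. Choose
$$\sigma:=\alpha'/2,\qquad q:=\lceil\exp(2\kappa P+2C_5+2)\rceil.$$
Since $(1-\sigma)(1-\alpha)\ge\kappa+\alpha'/2$, Theorem \ref{t:flat} applies to this $q$ if $\ell=\log C_X+C$ with $C$ large enough.

Let $\lambda$ be the law of $(y-y')/h$ for independent $y,y'\sim\nu_0$. It is supported in $B(0,2/h)$ and gives mass $\lesssim h^{\delta'}$ to every unit ball. By \eqref{e:box} and Jensen's inequality,
$$\|\K_{\mu_0,\nu_0}\|^{4q}\le\Big(\int|\hat\mu_0|^2\dif\lambda\Big)^q\le\int|\hat\mu_0|^{2q}\dif\lambda.$$
Let $\phi_h\le Cg_h$ be the uniform probability density on $B(0,h/4)$, and put $F:=\hat\mu_0^{\,q}\hat\phi_h$. On the support of $\lambda$ we have $|\hat\phi_h|\ge\frac12$. As $F$ is the Fourier transform of a function supported in $B(0,q+1)$, we have $F=F*\chi$ for a Schwartz function $\chi$ depending only on $q$ and $d$. Hence $|F|^2\lesssim|F|^2*|\chi|$, and
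$$\int|\hat\mu_0|^{2q}\dif\lambda\lesssim h^{\delta'}\|F\|_2^2\lesssim h^{\delta'}\|\eta_q\|_2^2\lesssim h^{-\kappa+(\frac12\log q-C_5)/P}\le h^{1/P}.$$
With $L_X:=(2C_X)^{2/(\alpha(1-\alpha))}\asymp e^P$, we conclude that
\begin{equation}\label{e:linear}
\|\K_{\mu_0,\nu_0}\|\lesssim h^\varepsilon,\qquad\varepsilon:=\frac1{4qP}\ge c\,\frac{L_X^{-2\kappa}}{\log L_X}.
\end{equation}

\subsubsection{General phases}
Passing to the adjoint if necessary, assume $L=L_X$. We may take $h$ small. Put $R:=h^{2/5}$, and choose maximal $R$-separated sets $\{x_i\}\subset X\cap I_0$ and $\{y_j\}\subset Y\cap J_0$. By regularity there are $\lesssim R^{-\delta-\delta'}$ pairs $(i,j)$. Partition $X\cap I_0$ and $Y\cap J_0$ into sets $E_i\subset B(x_i,R)$ and $F_j\subset B(y_j,R)$.

Let $H:=\partial^2_{xy}\Phi(x_i,y_j)$. On $E_i\times F_j$ we have $p=p(x_i,y_j)+O(R)$ and
$$\Phi(x,y)=\Phi(x,y_j)+\Phi(x_i,y)-\Phi(x_i,y_j)+\langle x-x_i,H(y-y_j)\rangle+O(R^3).$$
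The remainders change the kernel by $O(h^{1/5})$, and the terms depending on one variable do not affect the norm. Substitute
$$\tilde x=\frac{x-x_i}R,\qquad\tilde y=\frac{H(y-y_j)}{R\|H\|},\qquad\tilde h=\frac{h^{1/5}}{\|H\|}.$$
Since $R\tilde h\ge h^{2/3}$, the image of $R^{-\delta}\mu$ is $\delta$-regular on scales $[\tilde h,1]$ with the same constant $C_X$. Since $H^{-1}$ is uniformly bounded, the image of $\nu_{B(y_j,R)}$ gives mass $\lesssim\tilde h^{\delta'}$ to balls of radius $\tilde h$. So \eqref{e:linear} yields
$$\|1_{E_i}\B_h1_{F_j}\|\lesssim R^{(\delta+\delta')/2}\big(h^{\varepsilon/5}+h^{1/5}\big).$$
By \eqref{e:block}, $\|\B_h\|\lesssim h^{\varepsilon/5}$. \qed

\section{The induction on scales without doubling}\label{s:induction}

We now prove the upper bound in Theorem \ref{t:ms}. The normalization of $\Phi$ gives
\begin{equation}\label{e:cross}
|\Delta\Phi|\le|x-x'|\,|y-y'|.
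\end{equation}
Let $g:=c_d\gamma\le\frac1{20}$ be the gain in Lemma \ref{l:gain} below, where $c_d$ does not depend on the base $N$. Let $N:=\lceil C_dg^{-2}\rceil$ with $C_d$ large, and put
$$\rho:=N^{-1/4},\qquad K:=\lfloor\tfrac13\log_N(1/h)\rfloor,\qquad a_j:=h^{1/3}N^{-j},\qquad b_j:=N^{-1/2}h/a_j.$$

\subsection{A random discretization}
For $0\le j\le K$, let $V_j(X)$ consist of the half-open cubes of side $a_j$ and positive $\mu$-measure in a translated $N$-adic grid. Define $V_j(Y)$ in the same way, with side $b_j$. As $j$ increases, the cubes for $X$ shrink and the cubes for $Y$ grow.

A child of a cube of side $a$ is \emph{inner} if its distance to the boundary of that cube exceeds $\rho a$. A cube in $V_j(X)$ with $j<K$, or in $V_j(Y)$ with $j>0$, is \emph{good} if its inner children carry at least half of its mass. We put $\chi=1$ on good cubes and $\chi=0$ on the others. Let $X'$ and $Y'$ be the sets of points which lie in at least $3K/4$ good cubes.

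\begin{lemma}\label{l:grid}
The grids can be chosen so that $\mu(X'),\nu(Y')\ge1-e^{-K/30}$.
\end{lemma}

\begin{proof}
We treat $\mu$; the argument for $\nu$ is the same. Let $I_j(x)\in V_j(X)$ be the cube containing $x$. Put $o_j(x)=0$ if $I_{j+1}(x)$ is inner, and $o_j(x)=1$ otherwise. Since $(1+e^{-1})/2<e^{-1/3}$, the mean of $\exp(\frac13(1-\chi(I_j))-o_j)$ on each cube of $V_j(X)$ is at most $1$. Integrating one level at a time gives
$$\int\exp\sum_{j<K}\Big(\frac{1-\chi(I_j)}3-o_j\Big)\dif\mu\le1.$$
Translate the grid by a uniformly random vector in $[0,a_0)^d$. For fixed $x$, the $o_j(x)$ are then independent, and each equals $1$ with probability at most $4d\rho$. So some translate satisfies $\int\exp(\sum_jo_j)\dif\mu\le e^{8d\rho K}$. By Cauchy--Schwarz,
$$\int\exp\Big(\frac16\sum_{j<K}(1-\chi(I_j))\Big)\dif\mu\le e^{4d\rho K}.$$
Markov's inequality gives $1-\mu(X')\le e^{4d\rho K-K/24}\le e^{-K/30}$.
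\end{proof}

\begin{lemma}\label{l:gain}
If $I\in V_j(X)$ and $J\in V_{j+1}(Y)$ are good, then $\|\K_{\mu_I,\nu_J}\|^2\le1-g$.
\end{lemma}

\begin{proof}
Let $r:=\rho a_j\in[h^{2/3},h^{1/3}]$, so that $\rho b_{j+1}=h/r$. Take a maximal $r$-separated set among the points of $X$ in inner children of $I$. The balls of radius $r$ about these points lie in $I$, carry at least half of its mass, and split into $C_d$ disjoint families. One family therefore has $\mu_I$-measure at least $1/(2C_d)$. Choose a similar family of balls of radius $h/r$ in $J$.

For balls $E,F$ in the two families, \eqref{e:cross} gives $|\Delta\Phi|\le4h$ on $E\times F$. We have $\cos t\le1-t^2/10$ for $|t|\le4$. So \eqref{e:box} and Definition \ref{d:ms} give $\|\K_{\mu_E,\nu_F}\|^2\le1-\gamma/20$. Complete the families to partitions. By \eqref{e:block},
\[\|\K_{\mu_I,\nu_J}\|^2\le\sum_{E,F}\mu_I(E)\nu_J(F)\|\K_{\mu_E,\nu_F}\|^2\le1-c_d\gamma.\qedhere\]
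\end{proof}

\subsection{Inductive step}
Fix $f\in L^2(\nu)$ vanishing outside $Y'$. Choose points $y_J\in J\cap Y$ and, as in \cite{DJ18,BLT}, set
$$F_J(x):=\int e^{i(\Phi(x,y)-\Phi(x,y_J))/h}p(x,y)f(y)\dif\nu_J(y).$$
Let $\epsilon:=g/100$. For $I\in V_j(X)$ and $J\in V_j(Y)$ put
$$A(I,J):=\|F_J\|_{L^2(\mu_I)},\qquad B(I,J):=\diam I\cdot\Lip(F_J|_{I\cap I_0}),\qquad S:=A^2+\tfrac4\epsilon B^2.$$
For such pairs, $\diam I\diam J/h$ equals $\eta:=dN^{-1/2}$, which is at most $\epsilon/4$ by the choice of $N$.

\begin{proposition}\label{p:step}
Let $I\in V_j(X)$ and $J\in V_{j+1}(Y)$. Let $I',J'$ be random children of $I,J$, drawn according to $\mu_I,\nu_J$. Then
$$\E\,S(I',J)\le e^{g(5/4-\chi(I)-\chi(J))}\,\E\,S(I,J').$$
\end{proposition}

\begin{proof}
Let $A_-,B_-$ be the root mean squares of $A(I,J'),B(I,J')$, and let $A_+,B_+$ be those of $A(I',J),B(I',J)$. We have
$$F_J=\E\,e^{i\Psi_{J'}}F_{J'},\qquad\Psi_{J'}(x):=\big(\Phi(x,y_{J'})-\Phi(x,y_J)\big)/h.$$
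By \eqref{e:cross}, $\Lip\Psi_{J'}\le\diam J/h$. Also $|F_{J'}|\le A(I,J')+B(I,J')$ on $I\cap I_0$. The product rule gives
$$B_+\le\eta(A_-+B_-)+B_-/N\le\eta A_-+2\eta B_-.$$

Next let $c_{J'}:=\int F_{J'}\dif\mu_I$. Then $|c_{J'}|\le A(I,J')$, and $|F_{J'}-c_{J'}|\le B(I,J')$ on $I\cap I_0$. Fix $x_I\in I\cap X$, and for $y\in J'\cap Y$ put
$$\tilde f(y):=c_{J'}e^{i(\Phi(x_I,y_{J'})-\Phi(x_I,y))/h}.$$
Then $\|\tilde f\|_{L^2(\nu_J)}\le A_-$. By \eqref{e:cross}, $\K_{\mu_I,\nu_J}\tilde f(x)$ differs from $\E\,c_{J'}e^{i\Phi(x,y_{J'})/h}$ by at most $\eta A_-$. Writing $\tau:=\|\K_{\mu_I,\nu_J}\|\le1$, we obtain
$$A_+=\|F_J\|_{L^2(\mu_I)}\le(\tau+\eta)A_-+B_-.$$
Use $(a+b)^2\le(1+\epsilon)a^2+\frac2\epsilon b^2$ for $A_+$, and $(a+b)^2\le2a^2+2b^2$ for $B_+$. This gives
$$A_+^2+\tfrac4\epsilon B_+^2\le(\tau^2+3\epsilon)A_-^2+\tfrac3\epsilon B_-^2\le\max\big(\tau^2+3\epsilon,\tfrac34\big)\big(A_-^2+\tfrac4\epsilon B_-^2\big).$$
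The maximum is always at most $e^{g/4}$. By Lemma \ref{l:gain}, it is at most $e^{-3g/4}$ if both cubes are good.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{t:ms}}
Let $\omega(I)$ be the number of good cubes strictly containing $I$, and define $\omega(J)$ likewise. Put
$$\mathcal E_j:=\sum_{I\in V_j(X),\,J\in V_j(Y)}\mu(I)\nu(J)\,e^{g(\omega(I)-\omega(J))}S(I,J).$$
Children satisfy $\omega(I')=\omega(I)+\chi(I)$ and $\omega(J')=\omega(J)+\chi(J)$. So Proposition \ref{p:step} gives $\mathcal E_{j+1}\le e^{5g/4}\mathcal E_j$.

At level $0$ we have $\omega(I)=0$, and $\omega(J)\ge3K/4$ unless $F_J=0$. Moreover $S(I,J)\lesssim\|f\|^2_{L^2(\nu_J)}$, by \eqref{e:cross} and because $p\in C^1$. Thus $\mathcal E_0\lesssim e^{-3gK/4}\|f\|^2$.

At level $K$ we have $\omega(J)=0$ and $|\B_hf|^2\le\sum_J\nu(J)|F_J|^2$. Thus $\mathcal E_K\ge e^{3gK/4}\|1_{X'}\B_hf\|^2$.

It follows that $\|1_{X'}\B_h1_{Y'}\|^2\lesssim e^{-gK/4}$. By Lemma \ref{l:grid}, the rest of $\B_h$ has Hilbert--Schmidt norm $\lesssim e^{-K/60}$. Since $\log N\le C_d\log(2/\gamma)$, the bound follows. \qed

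\subsection{Proof of Corollary \ref{c:doubling}}
We verify Definition \ref{d:ms} for small $h$. Fix $x_0,y_0,r$, and put $s:=h/r$ and $H:=\partial^2_{xy}\Phi(x_0,y_0)$. On the two balls, uniform continuity of $\partial^2_{xy}\Phi$ gives $\Delta\Phi=\langle x-x',H(y-y')\rangle+o(h)$.

Let the covariance of $\mu_{B(x_0,r)}$ have orthonormal eigenvectors $e_i$ and eigenvalues $r^2\lambda_i$. Define $e_j'$ and $s^2\lambda_j'$ similarly for $\nu_{B(y_0,s)}$. Then
$$h^{-2}\,\E|\Delta\Phi|^2=4\Sigma+o(1),\qquad\Sigma:=\sum_{i,j}\lambda_i\lambda_j'\langle e_i,He_j'\rangle^2.$$

Let $\bar x$ be the mean of $\mu_{B(x_0,r)}$, let $x\in X\cap B(x_0,r/2)$, and put $a:=|\langle x-\bar x,e_i\rangle|/r\le\frac32$. The ball $B(x,ar/3)$ lies in $B(x_0,r)$. If $a\ge3h^{1/12}$, then by \eqref{e:growth} it has relative mass at least $A^{-1}(a/6)^D$, and so $\lambda_i\ge A^{-1}(a/6)^{D+2}$. In all cases $a\le6(A\lambda_i)^\vartheta+o(1)$, where $\vartheta:=1/(D+2)\le\frac12$. The same holds for $\nu$.

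Apply nonorthogonality at radii $r/2,s/2$, and expand the resulting differences in the two eigenbases. Since $|\langle e_i,He_j'\rangle|\le1$, we get
$$\frac{c_N}4\le144\sum_{i,j}(A^2\lambda_i\lambda_j')^\vartheta|\langle e_i,He_j'\rangle|+o(1)\le144d^2(A^2\Sigma)^\vartheta+o(1).$$
Hence $\Sigma\ge A^{-2}(c_N/C_d)^{D+2}$ for small $h$, and Theorem \ref{t:ms} applies. \qed

\section{Optimality}\label{s:examples}

Throughout this section $\Phi=-x\cdot y$ and $p=1$, so that $\B_h1(x)=\hat\nu(x/h)$.

\begin{lemma}\label{l:cantor}
Let $N,K$ be positive integers, let $h:=N^{-K}/2\pi$, and let $A,B\ge1$ satisfy $AB\le N/100$. Let $\nu_1$ be the law of $\sum_{j\ge1}b_jN^{-j}$, with independent integer digits $b_j\in[0,B]$. If $x$ is within $2N^{-K}$ of a number $\sum_{j=1}^Ka_jN^{-j}$ with integer digits $a_j\in[0,A]$, then
$$|\hat\nu_1(x/h)|\ge\exp\big(-CK(AB/N)^2\big).$$
\end{lemma}

\begin{proof}
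Let $d_j$ be the distance from $xN^{K-j}$ to $\ZZ$. Then $d_j\le4A/N$ for $j\le K$, and $d_j\le4AN^{K-j-1}$ for $j>K$. Therefore
\[|\hat\nu_1(x/h)|=\prod_j\big|\E\,e^{2\pi ib_jxN^{K-j}}\big|\ge\prod_j\cos(2\pi Bd_j)\ge\exp\Big(-CB^2\sum_jd_j^2\Big).\qedhere\]
\end{proof}

\subsection{Regular measures}
We prove Theorem \ref{t:main}(b) and the last assertion of Corollary \ref{c:fup}. For a large integer $N$, choose successively $A_j\in\{\lfloor N^\alpha\rfloor,\lceil N^\alpha\rceil\}$ so that $A_1\cdots A_j$ stays within a factor $2$ of $N^{\alpha j}$. Let $\mu_1$ be the law of $\sum a_jN^{-j}$, with independent digits $a_j$ uniform in $\{0,\dots,A_j-1\}$.

The occupied intervals of length $N^{-j}$ have mass $\asymp N^{-\alpha j}$ and occur in runs of length $A_j$. So for $x$ in the support and $r=tN^{-j}$ with $1\le t\le N$,
$$\mu_1(B(x,r))/r^\alpha\asymp\min(t,N^\alpha)/t^\alpha\in[1,N^{\alpha(1-\alpha)}].$$
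Define $\nu_1$ in the same way with $\alpha'$, and put $k:=\lfloor\delta\rfloor$. Using Lebesgue measure on the cubes, let $\mu$ and $\nu$ be the product measures on
$$[0,1]^k\times\operatorname{supp}\mu_1\times\{0\}^{d-k-1}\qquad\text{and}\qquad\{0\}^k\times\operatorname{supp}\nu_1\times[0,1]^{d-k-1}.$$
Suitable constant multiples of $\mu$ and $\nu$ are regular of dimensions $\delta$ and $\delta'$, with constants $CN^{\alpha(1-\alpha)/2}$ and $CN^{\alpha'(1-\alpha')/2}$. These are at most $C_X$ and $C_Y$ if $N:=\lfloor cL\rfloor$ with $c$ small.

Apply Lemma \ref{l:cantor} with $B=N^{\alpha'}$. If $\kappa>0$, take $A=N^\alpha$ and $X^*=X$. If $\kappa=0$, take $A=N^\alpha/100$, and let $X^*\subset X$ be the set where $a_1,\dots,a_K\le A$; then $\mu(X^*)\ge200^{-K}$. In both cases
$$\mu(X^*)^{1/2}\inf_{x\in X^*_h}|\hat\nu(x/h)|\gtrsim\exp(-CKN^{-2\kappa})\gtrsim h^{C\varepsilon_*}.$$
Testing $\B_h$ on the constant function proves Theorem \ref{t:main}(b).

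For \eqref{e:fup}, let $f$ be the convolution of $\nu$ with the uniform probability density on $B(0,ch)$. It is supported in $Y_h$ and satisfies $\|f\|_2^2\lesssim h^{\delta'-d}$. Also $|\mathscr F_hf(x)|\gtrsim h^{-d/2}|\hat\nu(x/h)|$ on $X_h$. Since $|X^*_h|\gtrsim h^{d-\delta}\mu(X^*)$, the norm in \eqref{e:fup} is $\gtrsim h^{\kappa/2+C\varepsilon_*}$. \qed

\subsection{Mean square nonorthogonality}
We prove the last assertion of Theorem \ref{t:ms}. It suffices to take $d=2$. Let $x_1,x_2,y_1,y_2$ be independent numbers in $[0,1]$ whose base $N$ digits are independent and uniform in $\{0,1\}$. Let $\mu$ and $\nu$ be the laws of $(x_1,N^{-1/2}x_2)$ and $(y_1,N^{1/2}y_2)$. For $h=N^{-K}/2\pi$, Lemma \ref{l:cantor} in each coordinate gives $\|\B_h\|\ge\exp(-CKN^{-2})$. So we need only verify Definition \ref{d:ms} with $\gamma=cN^{-2}$, for large $N$ and $K$.

Let $v_1(r)$ and $v_2(r)$ be the largest elements of $N^{\ZZ}$ and $N^{\ZZ+1/2}$ not exceeding $r/4$. Consider a small ball of radius $r$ centered on either support. It contains the set obtained from its center by freeing, in coordinate $i$, the digits of weight at most $v_i(r)$. Freeing one more digit in each coordinate covers the part of the support in the ball. So the first set carries at least a quarter of the mass of the ball, and the covariance on the ball is at least $c\operatorname{diag}(v_1(r)^2,v_2(r)^2)$. Hence
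$$\E|\Delta\Phi|^2\ge c\sum_iv_i(r)^2v_i(h/r)^2.$$
For one value of $i$ we have $v_i(r)\ge N^{-1/2}r/4$. Then $v_i(r)v_i(h/r)\ge N^{-3/2}h/16>N^{-K-2}$. This product is an integer power of $N$, so it is at least $N^{-K-1}\ge h/N$. \qed

\subsection{The power of $c_N$}\label{s:exD}
Fix $D\ge1$ and a large integer $m$. Let $t=\sum t_j3^{-j}$ have independent digits, equal to $1$ with probability $3^{-D}$ and otherwise equally likely to be $0$ or $2$. Put
$$\varphi:=\sum_{j\ge m}3^{-j}1_{\{t_{j-m+1}=\dots=t_j=1\}}.$$
Let $\mu$ be the law of $(t,\varphi)$, and let $\nu$ be length measure on $\{0\}\times[0,1]$.

Fixing $j$ digits gives a piece of $X$ of diameter at most $C3^{-j}$. Pieces over adjacent triadic intervals have masses within a factor $3^D$ of each other, and fixing one more digit loses at most a factor $3^D$. So \eqref{e:growth} holds with $A$ depending only on $D$.

After any $j$ digits we may continue with only zeros, or with one zero, $m$ ones and then zeros. The two values of $\varphi$ differ by $3^{-j-m-1}$. Thus $(X,Y)$ is nonorthogonal with $c_N\asymp3^{-m}$.

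The vanishing of a term of $\varphi$ is a decreasing event in the independent variables $1_{\{t_j=1\}}$. Such events are positively correlated by Harris's inequality \cite{Ha}, so $\varphi\le3^{-K}$ with probability at least $(1-3^{-Dm})^K$. On this event $|\B_h1|\ge\frac12$ for $h=3^{-K}$. The decay exponent is therefore at most $C3^{-Dm}$, which is a constant multiple of $c_N^D$.

\section{Applications}\label{s:app}

\subsection{Neighborhoods of regular sets}
Let $\delta,\delta',\Phi$ be as in Theorem \ref{t:main}(a). Let $\mu,\nu$ be regular on scales $[\rho,1]$, where $\rho\le h^{2/3}/8$, and convolve them with the uniform probability density on $B(0,2\rho)$. The new measures are regular on scales $[h^{2/3},1]$ with constants $2^dC_X$ and $2^dC_Y$. Their densities are $\gtrsim\rho^{\delta-d}$ on $X_\rho$ and $\gtrsim\rho^{\delta'-d}$ on $Y_\rho$.

Let $\B_h^{\mathrm{Leb}}$ be the operator with kernel $e^{i\Phi/h}p$ on $I_0\times J_0$ with respect to Lebesgue measure. Theorem \ref{t:main}(a) gives
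\begin{equation}\label{e:leb}
\|1_{X_\rho}\B_h^{\mathrm{Leb}}1_{Y_\rho}\|_{L^2\to L^2}\lesssim\rho^{d-(\delta+\delta')/2}h^{c\varepsilon_*}.
\end{equation}
Taking $\rho=h$ and multiplying by $(2\pi h)^{-d/2}$ completes the proof of Corollary \ref{c:fup}.

\subsection{Additive energy}
\begin{proof}[Proof of Corollary \ref{c:energy}]
Translate so that $0\in X$; then $\mu_0$ is a multiple of $\mu$. Take $\sigma=\frac12$, $q=\lceil e^{2C_5+2}\rceil$ and $\ell=\log C_R+C$, with $C$ large enough for Theorem \ref{t:flat} to apply. Then $h^d\|\eta_q\|_2^2\lesssim h^{\delta+1/P}$, while $h^d\|\eta_1\|_2^2\lesssim h^\delta$. Plancherel's theorem and H\"older's inequality give
$$h^d\|\eta_2\|_2^2\lesssim h^{\delta+1/((q-1)P)}.$$
The left side equals $h^d\int g_{\sqrt2h}(x_1+x_2-x_3-x_4)\dif\mu_0^{\otimes4}$, which dominates a constant multiple of the energy.
\end{proof}

\subsection{Convex cocompact hyperbolic manifolds}
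\begin{proof}[Proof of Corollary \ref{c:gap}]
Regard $\Lambda$ as a subset of $S^d$. For $\chi\in C^\infty(S^d\times S^d)$ supported off the diagonal, let $B_\chi$ be the operator on $L^2(S^d)$ with kernel $(2\pi h)^{-d/2}|x-y|^{2i/h}\chi(x,y)$. We use \cite[Theorem 3]{DZ}. Its hypothesis is that for each $\epsilon>0$ there is $\vartheta\in(0,1)$ such that
$$\|1_{\Lambda_{Ah^\vartheta}}B_\chi1_{\Lambda_{Ah^\vartheta}}\|\lesssim h^{\beta-\epsilon}$$
for all $\chi$ and all fixed $A>0$. Its conclusion implies that, for each $\epsilon>0$, there are only finitely many poles with $\operatorname{Im}\lambda>-\beta+\epsilon$.

In stereographic coordinates the phase is $2\log|x-y|$, up to functions of one variable. Its mixed Hessian is a nonzero multiple of a reflection, and so is invertible. By a partition of unity and \eqref{e:leb}, the norm above is $\lesssim h^{\vartheta(d-\delta)-d/2+c\varepsilon_*}$ for $\vartheta>2/3$. Taking $\vartheta$ close to $1$ verifies the hypothesis with $\beta=d/2-\delta+c\varepsilon_*$. Halving $c$ gives the corollary.
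\end{proof}

\end{document}
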